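\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\RP}{\mathbb{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title{Fermi Acceleration and Sobolev Instability of Spherical Capillary Water Waves}
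\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
This paper shows that a spherical water drop at rest under zero gravity is nonlinearly unstable in every Sobolev space of sufficiently high order, and that the instability sets in on the time scale of the local Cauchy theory. Smooth irrotational data of size $\eps$ can be amplified by a factor $A$ within time $O(\eps^{-1}\log A)$, for any $2\le A\le\eps^{-2}$. In particular, the extended Sobolev stability estimates known for periodic water waves are false for the drop. The obstruction is geometric: short ripples are accelerated by repeated capture into resonances of the geodesic flow of the oscillating interface.
\end{abstract}

\section{Introduction}
In \cite{Shao2023}, Shao brought the equation of a capillary water drop into para-differential form, with the long-time behaviour of small oscillations in view. We take up that question in Sobolev spaces, and show that small oscillations need not remain small beyond the time scale of the local theory.

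\subsection{The Equation of an Oscillating Drop}
Consider an ideal, incompressible, irrotational fluid held together by surface tension alone. Take the density and the surface tension to be $1$, and suppose that the fluid fills the region
$$
\Omega_t=\{\rho x:\ x\in\Sp,\ 0\le\rho<1+\zeta(t,x)\}.
$$
The velocity potential $\Phi$ is harmonic in $\Omega_t$. With $N$ the outer normal and $H$ the sum of the principal curvatures, the conditions on $\partial\Omega_t$ are
\begin{equation}\label{EQ}\tag{EQ}
\text{normal velocity}=\partial_N\Phi,
\qquad
\partial_t\Phi+\tfrac12|\nabla\Phi|^2+H=\text{a function of }t.
\end{equation}
This is an evolution equation for $\zeta$ and $\phi(t,x)=\Phi(t,(1+\zeta)x)$. We require that the volume be $4\pi/3$, that the center of mass rest at the origin, and that $\phi$ have mean zero. The natural phase spaces are
$$
\cX^s=H^{s+1/2}(\Sp)\times H^s(\Sp).
$$
Near the ball $(\zeta,\phi)=0$, the conserved energy controls the $\cX^{1/2}$ norm. Spherical harmonics of degree $n$ oscillate with Rayleigh's frequency $\Lambda(n)=\sqrt{n(n-1)(n+2)}$.

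Local well-posedness is due to Beyer--G\"unther \cite{BeGu1998}; see also \cite{CoSh2007,ShZe2008}. It was obtained for small data in $\cX^s$, $s>3$, in \cite{Shao2023}. The energy method keeps data of size $\eps$ at size $O(\eps)$ for a time of order $\eps^{-1}$.

\subsection{Instability on the Time Scale of the Local Theory}
Our main result says that this time cannot be improved.

\begin{theorem}\label{Thm1}
There is a number $s_0$ such that for each $s\ge s_0$ there are $\eps_s,C_s>0$ with the following property. Given $0<\eps<\eps_s$ and $2\le A\le\eps^{-2}$, there are a time
$$
T\le C_s\,\eps^{-1}\log A
$$
and a solution $(\zeta,\phi)\in C^\infty([0,T]\times\Sp)$ of \eqref{EQ} such that
$$
\|(\zeta,\phi)(0)\|_{\cX^s}\le\eps,\qquad
\|(\zeta,\phi)(T)\|_{\cX^s}\ge A\eps,\qquad
\sup_{0\le t\le T}\|(\zeta,\phi)(t)\|_{C^{10}}\le C_s\eps .
$$
\end{theorem}

Taking $A$ fixed, and then $A=\eps^{-2}$, we obtain the following.

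\begin{corollary}\label{Cor1}
Let $s\ge s_0$. Data of size $\eps$ in $\cX^s$ can grow by any fixed factor in time $O(\eps^{-1})$, and can reach size $\eps^{-1}$ in time $O(\eps^{-1}\log\eps^{-1})$. Thus the ball is Lyapunov unstable in $\cX^s$, and there is no $\alpha>0$ for which all data of size $\eps$ stay bounded in $\cX^s$, uniformly in $\eps$, up to time $\eps^{-1-\alpha}$.
\end{corollary}

In \cite{Shao2022}, Shao proposed to pass beyond $\eps^{-1}$ by a normal form reduction, and identified the resonances $\Lambda(n_1)+\Lambda(n_2)=\Lambda(n_3)$ as the obstacle. Conjecture 2.3 there predicts a lifespan beyond $\eps^{-1-\alpha}$ for some $\alpha>0$ if these resonances are finite in number. Corollary \ref{Cor1} shows that the Sobolev estimate which such a reduction is meant to provide is false, whatever the solutions of the Diophantine equation may be.

\begin{remark}
We do not prove that a singularity forms. Our solutions are smooth on $[0,T]$, and the growth takes place at very high frequencies. Whether solutions continue to \emph{exist} up to time $\eps^{-1-\alpha}$, with large Sobolev norms, is not decided here. We have not tried to optimize $s_0$.
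\end{remark}

\subsection{Long-time Behaviour of Periodic Water Waves}
For periodic water waves with surface tension, the known results point the other way. With a one-dimensional interface, Sobolev stability holds up to time $\eps^{-2}$ even in the presence of three-wave resonances \cite{BFF2021}, and up to time $\eps^{-N}$ for almost all values of the surface tension \cite{BD2018,BMM2024}. With a two-dimensional periodic interface and generic parameters, Ionescu--Pusateri \cite{IoPu2019} reached $\eps^{-5/3+}$, and Feola--Montalto--Murgante \cite{FMM2026} recently reached $\eps^{-2}$. On spheres, Delort \cite{Delort2015} proved stability up to time $\eps^{-N}$ for quasi-linear Hamiltonian Klein--Gordon equations with generic mass.

Growth of Sobolev norms from small data was constructed for the cubic Schr\"odinger equation in \cite{CKSTT2010}, and for quasi-linear Schr\"odinger equations in \cite{MM2024,CGIS2026}. The closest result to ours is due to Langella--Maspero--Murgante--Terracina \cite{LMMT2026}. They obtain growth at time $\eps^{-2}\log\eps^{-1}$ for two-dimensional gravity waves with nonzero constant vorticity satisfying an arithmetic condition. There, as here, a few low modes drive a small high-frequency wave. Their mechanism is a transport term which dominates the sublinear dispersion. For the drop the dispersion is the dominant term, there is no vorticity, and there is no parameter to adjust.

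\subsection{Explanation of the Mechanism}
A ripple of frequency $h^{-1}$ runs along the geodesics of the interface at speed $h^{-1/2}$, so it sees a slowly changing metric. A graph of height $\eps$ over a plane has a metric which is flat up to $O(\eps^2)$. Over a sphere, the metric changes at order $\eps$. The average of this change along great circles does not vanish (compare \cite{Guillemin1976}), and makes the planes of the geodesics precess.

We use an axisymmetric oscillation of degree two as a background. Its geodesic flow is integrable and the two actions are adiabatic invariants, so nothing is gained yet. However, the precession rate sweeps through rational multiples of the orbital frequency. We add a much smaller wave of size $\delta$, with azimuthal number $Q\simeq\eps^{-1}$, which opens a pendulum-like island at such a resonance. A ripple trapped in the island is dragged along with it, and its frequency is multiplied by $1+c\eps$. The ripple is then released, waits, and is captured again.

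Capture into resonance and the area bookkeeping at a separatrix are classical; see Neishtadt \cite{Neishtadt1975}, Henrard \cite{Henrard1982} and \cite{AKN2006}. Kuksin--Neishtadt \cite{KN2013} discuss the question of a quantum counterpart. Energy growth by switching between different adiabatic regimes appears in Mather's acceleration problem \cite{BT1999,GT2008}, and in \cite{GRT2014,Turaev2016}.

Two difficulties are specific to our problem. First, capture is normally a rare event, while we need at least of order $\eps^{-1}$ captures in a row. We arrange that the island is born at just the right moment to swallow almost all of the ripple. Second, no external forcing is available: the small wave must itself evolve by \eqref{EQ}. We show that, because of dispersion, its resonant coefficients can nevertheless be prescribed at any finite set of times.

Section \ref{2} constructs the background, and Section \ref{3} describes short waves by measures on phase space. Sections \ref{4} and \ref{5} design the small wave. Section \ref{6} treats capture and release, and Section \ref{7} concludes the proof.

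\section{Preliminary: Cauchy Theory and the Background}\label{2}
All our solutions are even under $x\to-x$. This class is preserved by the flow, and in it the center of mass is automatically at rest at the origin. We regard even functions as functions on $\RP=\Sp/\pm$. The round metric, its connection and its measure are $g_0$, $\nabla_0$ and $\mu_0$.

\subsection{The Hamiltonian}
Put $f=\frac13((1+\zeta)^3-1)$ and $u=(f,\phi)$. Both components have mean zero, and \eqref{EQ} is the Hamiltonian system \cite{Zakharov1968,BeGu1998}
$$
\partial_tu=X(u):=(\nabla_\phi\bH,-\nabla_f\bH),\qquad
\bH=\mathrm{Area}(\partial\Omega)+\frac12\int_\Omega|\nabla\Phi|^2 .
$$
With $\Pi^{(n)}$ the projection to spherical harmonics of degree $n$, set
$$
\|u\|_\sigma^2=\sum_{n\ge2}n^{2\sigma}\Big((n-1)(n+2)\|\Pi^{(n)}f\|_{L^2}^2+n\|\Pi^{(n)}\phi\|_{L^2}^2\Big).
$$
When $\zeta$ is small in $L^\infty$, Moser's inequalities give $\|u\|_{s-1/2}\simeq_s\|(\zeta,\phi)\|_{\cX^s}$.

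\begin{lemma}\label{Taylor}
For small $\|u\|_2$ we have $\bH=4\pi+\frac12\|u\|_0^2+\sum_{k\ge3}\bH_k(u,\dots,u)$, where the $\bH_k$ are symmetric multilinear forms and
$$
|\bH_k(u_1,\dots,u_k)|\le C^k\|u_1\|_0\|u_2\|_0\prod_{j\ge3}\|u_j\|_2 .
$$
On spherical harmonics of degrees $n_1,\dots,n_k$, the form $\bH_k$ vanishes unless $n_1\le n_2+\dots+n_k$.
\end{lemma}
\begin{proof}
The area is $\int\rho\sqrt{\rho^2+|\nabla_0\rho|^2}\,d\mu_0$ with $\rho=(1+3f)^{1/3}$. Its expansion starts with $4\pi+\frac12\int(|\nabla_0f|^2-2f^2)$. The integrand is analytic in $(f,\nabla_0f)$, so we may put two factors in $H^1$ and the others in $W^{1,\infty}$.

For the kinetic energy, extend $f,\phi$ harmonically to the unit ball $B$, and parametrize $\Omega$ by $y\to(1+3f(y))^{1/3}y$. The Dirichlet integral becomes $\int_B(1+\mathcal B)\nabla\Phi\cdot\nabla\Phi$. The matrix $\mathcal B$ is analytic in $(y,f,\nabla f)$ and vanishes with $(f,\nabla f)$. If $\mathcal P$ is the orthogonal projection onto $\nabla H_0^1(B)$, then $\nabla\Phi=(1+\mathcal{PB})^{-1}\nabla\phi$, and the integral equals
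$$
\int_B|\nabla\phi|^2+\sum_{j\ge0}(-1)^j\int_B\nabla\phi\cdot\mathcal B(\mathcal{PB})^j\nabla\phi .
$$
Polarize, and estimate the two factors containing $u_1,u_2$ in $L^2(B)$. All other factors lie in the algebra $H^2(B)\subset L^\infty$, on which $\mathcal P$ is bounded. So the parts of the chain outside the two chosen factors are bounded functions, and the part between them is a bounded operator on $L^2$. This gives the estimate. The last claim follows from rotation invariance and the Clebsch--Gordan rule.
\end{proof}

\subsection{Energy Estimates}
We need the usual estimates with explicit growth rates. The use of time derivatives in the proof goes back at least to \cite{Schweizer2005,CoSh2007}.

\begin{proposition}\label{Energy}
There are $R_0,R_1>0$ with the following properties. In (1) and (2), $u$ is a smooth solution with $\|u\|_6\le R_0$ on $[0,T]$.

(1) If $\partial_t\tilde u=X(\tilde u)+r$ and $\|\tilde u\|_6\le R\le R_0$ on $[0,T]$, then
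$$
\|(u-\tilde u)(t)\|_0\le Ce^{CRt}\Big(\|(u-\tilde u)(0)\|_0+\int_0^t\|r\|_0\Big).
$$

(2) If $m\ge6$ is an integer and $\|u\|_{3(m-1)/2}\le R$ on $[0,T]$, then
$$
\|u(t)\|_{3m/2}\le Ce^{CRt}\big(\|u(0)\|_{3m/2}+R^2\big),
$$
where $C$ depends on $m$ and on an upper bound for $R$.

(3) Smooth data with $\|u(0)\|_9\le R_1$ give a unique smooth solution on $[0,1]$.
\end{proposition}
\begin{proof}
Write $X=\sum_{k\ge1}X_k$ with $X_k$ multilinear. Split $X_k=\sum_iX_{k,i}$, where in $X_{k,i}$ the $i$-th input is the first one of largest degree. Let $n_i$ be that degree, $n_*$ the second largest input degree, and $n_0$ the output degree. By Lemma \ref{Taylor}, $|n_0-n_i|\le kn_*$, and the corresponding piece is bounded in $\|\cdot\|_0$ by $C^kn_0^{3/2}\|u_i\|_0\prod_{l\ne i}\|u_l\|_2$. For $\sigma\ge0$ we have
$$
n_0^{\sigma+3/2}\le2n_i^{\sigma+3/2}+C_\sigma k^{\sigma+3}n_i^\sigma n_*^{3/2}.
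$$
Apply Schur's test in $(n_0,n_i)$ and the Cauchy--Schwarz inequality in the other degrees. For any $b_l\ge0$, with $b=\sum_{l\ne i}b_l$, this gives
\begin{equation}\label{Tame}
\|X_{k,i}(u_1,\dots,u_k)\|_\sigma\le C^k\big(\|u_i\|_{\sigma+b+3/2}+C_\sigma k^{\sigma+3}\|u_i\|_{\sigma+b}\big)\prod_{l\ne i}\|u_l\|_{6-b_l},
\end{equation}
where $C$ is absolute.

(1) Put $v=u-\tilde u$ and $\mathcal E=\bH(u)-\bH(\tilde u)-D\bH(\tilde u)v\simeq\|v\|_0^2$. By antisymmetry, $D\bH(u)-D\bH(\tilde u)$ annihilates $X(u)-X(\tilde u)$. Hence
$$
\dot{\mathcal E}=\big(D\bH(u)-D\bH(\tilde u)-D^2\bH(\tilde u)v\big)X(\tilde u)-D^2\bH(\tilde u)[r,v]=O\big(R\mathcal E+\|r\|_0\sqrt{\mathcal E}\big).
$$

(2) Write $u^{(j)}=\partial_t^ju$ and $M_m=\max_{j\le m}\|u^{(j)}\|_{3(m-j)/2}$. By the Leibniz rule, $u^{(j+1)}-X_1u^{(j)}$ is a sum of terms $X_{k,i}(u^{(j_1)},\dots,u^{(j_k)})$ with $k\ge2$ and $\sum j_l=j$. At most $j$ factors are differentiated, so the sums over $k$ converge if $R_0$ is small. Induction on $j$, using \eqref{Tame} with $b_l=3j_l/2$, gives $M_{m-1}\le CR$.

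In a term with $j_i<j$, some other factor has $j_l\ge1$, and we lower its $b_l$ by $3/2$. Since $6+\frac32\le\frac32(m-1)$, we obtain for $j<m$
$$
\|u^{(j+1)}-X_1u^{(j)}\|_{3(m-j-1)/2}\le C_0R_0\|u^{(j)}\|_{3(m-j)/2}+CR^2,
$$
with $C_0$ absolute. As $\|X_1v\|_\sigma\simeq\|v\|_{\sigma+3/2}$ uniformly in $\sigma$, the quantities $M_m$, $\|u\|_{3m/2}$ and $\|u^{(m)}\|_0$ are comparable up to $CR^2$. The same choice of the $b_l$ shows that
$$
\|u^{(m+1)}-DX(u)u^{(m)}\|_0\le CRM_m .
$$
The operator $DX(u)$ is antisymmetric for the form $D^2\bH(u)$, and $\partial_tD^2\bH(u)=O(R)$ with respect to $\|\cdot\|_0$. So $D^2\bH(u)[u^{(m)},u^{(m)}]\simeq\|u^{(m)}\|_0^2$ has derivative $O(RM_m^2)$, and Gr\"onwall's inequality applies.

(3) The proof of (2) applies to the Galerkin truncations of $\bH$. The case $m=6$ gives a uniform existence time, and induction on $m$ gives uniform $C^\infty$ bounds. Pass to the limit. Uniqueness follows from (1).
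\end{proof}

\subsection{The Background Oscillation}
Write $\Lambda=\Lambda(2)=\sqrt8$, and let
$$
u_1=\big(x_3^2-\tfrac13\big)\big(\cos\Lambda t,\,-\tfrac\Lambda2\sin\Lambda t\big),
$$
which solves $\partial_tu_1=X_1u_1$. The function $X_2(u_1,u_1)$ has degrees $2,4$ and time frequencies $0,\pm2\Lambda$, while $\Lambda(4)=3\Lambda$. Hence $\partial_tu_2=X_1u_2+X_2(u_1,u_1)$ has a periodic axisymmetric solution of degree at most four.

\begin{proposition}\label{Background}
There is $c_0>0$ such that, for small $\eps$, the solution $u^0$ with data $\eps u_1(0)+\eps^2u_2(0)$ exists up to time $T_\eps=c_0\eps^{-1}\log\eps^{-1}$. It is smooth and axisymmetric, and $\|u^0-\eps u_1\|_{28}\le\eps^{1+1/50}$ on $[0,T_\eps]$.
\end{proposition}
\begin{proof}
The function $\tilde u=\eps u_1+\eps^2u_2$ has residual $O(\eps^3)$. As long as $\|u^0-\tilde u\|_{28.5}\le\eps$, Proposition \ref{Energy} gives $\|u^0-\tilde u\|_0\le C\eps^2e^{C\eps t}$ and $\|u^0\|_{30}\le C\eps e^{C\eps t}$. By interpolation, $\|u^0-\tilde u\|_{28.5}\le C\eps^{1+1/20}e^{C\eps t}$. This is at most $\eps^{1+1/40}$ on $[0,T_\eps]$ if $c_0$ is small.
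\end{proof}

From now on $\eps$ is small and \emph{fixed}, and $T\le T_\eps$. Constants may depend on $\eps$ unless they are written $C_s$ or $c_s$. The same bootstrap, with $u^0$ in place of $\eps u_1$, proves the following.

\begin{lemma}\label{Perturb}
Let $\tilde u^\delta$ be smooth, with residual $r^\delta$. Suppose that $\|\tilde u^\delta-u^0\|_{30}+\|r^\delta\|_0\to0$ uniformly on $[0,T]$ as $\delta\to0$. Then for small $\delta$ the solution $u$ with data $\tilde u^\delta(0)$ is smooth on $[0,T]$, and there
$$
\|u-\tilde u^\delta\|_0\le C\sup_t\|r^\delta\|_0,\qquad\|u-u^0\|_{28}\to0 .
$$
If the data are bounded in $C^\infty$, so are the solutions.
\end{lemma}

\section{Short Waves on the Interface}\label{3}
We use the standard pseudo-differential and semiclassical calculus \cite{Zworski2012}. Operators in $\Psi^m$ depend smoothly on $t$, and their symbols have expansions in powers of $|\xi|^{-1/2}$.

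\subsection{Reduction to a Scalar Equation}
Let $u$ be a small smooth solution on $[0,T]$. Let $g(t)$ be the induced metric pulled back to $\Sp$, with area element $j\,d\mu_0$. As in \cite{Shao2023}, let $\mathfrak b$ be the radial velocity at the interface, and $\mathfrak v=(1+\zeta)^{-2}(\nabla_0\phi-\mathfrak b\nabla_0\zeta)$. Put
$$
\omega(t,x,\xi)=|\xi|_{g(t)}^{3/2}.
$$

\begin{lemma}\label{Scalar}
The linearized equation $\partial_tw=DX(u)w$ is well-posed in every norm $\|\cdot\|_\sigma$, $\sigma\in\mathbb R$. For each $d>0$ there are $P\in\Psi^{3/2}$ and $E=(E_1,E_2)$ such that
$$
(\partial_t-DX(u))E=E(\partial_t+iP)\mod\Psi^{-d}.
$$
Here $P=P_0\bmod\Psi^{-1/2}$, and $P_0$ is self-adjoint with symbol $\omega+\mathfrak v\cdot\xi$ modulo order $1/2$. The operators $E_1,E_2$ are elliptic of orders $-1/4$ and $1/4$, with principal symbols determined by $g$. All bounds are uniform for families of solutions bounded in $C^\infty$. If $u$ is axisymmetric, then $P$ and $E$ commute with rotations about the axis.
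\end{lemma}
\begin{proof}
A variation $w=(f',\phi')$ displaces the interface by the normal distance $\nu=f'/j$. In terms of the good unknown $\psi=\phi'-\mathfrak bf'/(1+\zeta)^2$, the linearization of \eqref{EQ} takes the well-known form (see \cite{Lannes2005,ShZe2008})
$$
\partial_tf'+\mathrm{div}_{g_0}(\mathfrak vf')=\mathcal A\psi,\qquad
\partial_t\psi+\mathfrak v\cdot\nabla_0\psi=-\mathcal Cf'.
$$
Here $\mathcal A$ is $j$ times the Dirichlet--Neumann operator of $\Omega_t$, and $\mathcal Cf'=-(\Delta_g+c)\nu$ with $c$ a smooth function. We omit the smoothing terms which fix the means. Both operators are self-adjoint on $L^2(\mu_0)$. They are classical, with principal symbols $j|\xi|_g$ and $j^{-1}|\xi|_g^2$; for $\mathcal A$ see \cite[Chapter 12, Appendix C]{Taylor2011}.

We symmetrize as in \cite{ABZ2011,Shao2023}. Put $\mathcal S=j^{1/2}(1-\Delta_g)^{1/8}j^{-1}$ and $z_\pm=\mathcal Sf'\pm i(\mathcal S^*)^{-1}\psi$. The operators $\mathcal{SAS}^*$ and $(\mathcal S^*)^{-1}\mathcal C\mathcal S^{-1}$ are self-adjoint, and both have principal symbol $\omega$. In the system for $(z_+,z_-)$, the diagonal entries are therefore skew-adjoint, with symbols $\mp i\omega-i\mathfrak v\cdot\xi$ modulo order $1/2$. The off-diagonal entries have order $1/2$.

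The difference of the diagonal entries is elliptic. So an off-diagonal term of order $m\le1/2$ is reduced to order $m-1/2$ by conjugation with the identity plus an off-diagonal operator of order $m-3/2$. This changes the diagonal by $\Psi^{-1/2}$. Finitely many steps give $P$ and $E$. Well-posedness of the decoupled equations follows by commuting with powers of their elliptic self-adjoint parts. All constructions can be made equivariant.
\end{proof}

\subsection{Measures on Phase Space}
Let $u^\delta$ be a family of solutions bounded in $C^\infty$, with symbols $\omega^\delta$ and $\mathfrak v^\delta$. We tie the wavelength $h$ to $\delta$, and define a derivation on $T^*\RP\setminus0$, by
\begin{equation}\label{Scales}
h=\delta^{400},\qquad\eta=h^{1/2},\qquad
\cD F=\partial_tF+\{\eta^{-1}\omega^\delta+\mathfrak v^\delta\cdot\xi,\,F\}.
\end{equation}
A family $F(t,x,\xi)$ is called \emph{moderate} if it is supported in a fixed compact subset of $\{\xi\ne0\}$ and satisfies $|\partial^\gamma F|\le C_\gamma\delta^{-10(1+|\gamma|)}$ for all derivatives in $(t,x,\xi)$. Let $U(t)$ be the unitary propagator of $\partial_tz+iP_0z=0$.

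\begin{lemma}\label{Liouville}
To each operator $\Gamma\ge0$ on $L^2(\RP)$ with trace one there correspond positive measures $\mm_t$ on $T^*\RP$, of mass at most one and linear in $\Gamma$, with the following properties.

(1) The density of $\mm_t$ is at most $Ch^{-2}\|\Gamma\|$, with $C$ absolute.

(2) For moderate $F$ we have $\int F\,d\mm_t=\Tr\big(\Op_h(F)U\Gamma U^*\big)+O(h^{1/2})$, and
$$
\frac{d}{dt}\int F\,d\mm_t=\int\cD F\,d\mm_t+O(\delta^{100}).
$$
\end{lemma}
\begin{proof}
Take a finite atlas and a partition of unity $\sum\chi_i^2=1$. Let $\mm_t$ be the sum of the Husimi measures of $\chi_iU\Gamma U^*\chi_i$, restricted to the charts. Their densities are $(2\pi h)^{-2}$ times the expectations in Gaussian coherent states, which gives (1).

We have $\int F\,d\mm_t=\Tr(\Op^+_h(F)U\Gamma U^*)$, where $\Op_h^+$ is an anti-Wick quantization. Moderate symbols lie in $\delta^{-10}S_{1/40}$, and $\Op^+_h(F)-\Op_h(F)$ has symbol in $h\delta^{-30}S_{1/40}$. Away from $\xi=0$, the operator $h^{3/2}P_0$ is semiclassical with symbol $\omega^\delta+\eta\,\mathfrak v^\delta\cdot\xi+O(h)$. The commutator formula gives
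$$
\partial_t\Op_h^+(F)+i[P_0,\Op_h^+(F)]=\Op_h^+(\cD F)+O(\eta\delta^{-50})
$$
in operator norm. This proves (2).
\end{proof}

\section{Geodesic Flow of the Background}\label{4}
\subsection{Action-angle Variables}
Let $\omega_0$ be the symbol $\omega$ of the background $u^0$. Let $\theta,\varphi$ be the colatitude and the longitude. For each $t$ the metric is one of revolution, with actions
$$
L=\xi_\varphi,\qquad I=L+\frac1{2\pi}\oint\xi_\theta\,d\theta .
$$
We work in the region where $\mu:=L/I$ lies in $(1/4,3/4)$. The conjugate angles $(\alpha,\beta)$ of $(I,L)$ are smooth in $t$ and homogeneous of degree zero. Rotation about the axis translates $\beta$. The antipodal map sends $\alpha$ to $\alpha+\pi$, so the harmonics on $T^*\RP$ are $e^{i(p\alpha+k\beta)}$ with $p$ even.

On the round sphere $I=|\xi|$, and the mean of $x_3^2$ along a great circle is $(1-\mu^2)/2$. Since $g=(1+2\zeta)g_0+O(\eps^2)$, first-order perturbation of the action integral and Proposition \ref{Background} give
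$$
|\xi|_g=I\Big(1+\frac\eps2\big(\mu^2-\tfrac13\big)\cos\Lambda t+O(\eps^{1+1/50})\Big),
$$
with two derivatives in $(t,\mu)$. Thus the frequency ratio satisfies
\begin{equation}\label{Ratio}
\varrho(t,\mu):=\frac{\partial_L\omega_0}{\partial_I\omega_0}=\eps\mu\cos\Lambda t+O(\eps^{1+1/50})\quad\text{in }C^1 .
\end{equation}
The harmonic $e^{i(p\alpha+k\beta)}$ is \emph{resonant} where $p+k\varrho=0$.

\subsection{The Itinerary}
Put
$$
Q=\lceil8/\eps\rceil,\qquad\mu_1=\sqrt2/4,\qquad\mu_2=1/2,\qquad K=300 .
$$
We define a continuous path $\bar\mu(t)$, starting at $\mu_1$, which the ripple will be made to follow. In each period of $\cos\Lambda t$, the path does the following:
\begin{itemize}
\item it stays at $\mu_1$ until $\varrho$ reaches $-2/Q$ from below;
\item it follows the curve $\varrho=-2/Q$ until it reaches $\mu_2$;
\item it stays at $\mu_2$ until $\varrho$ reaches $2/Q$;
\item it follows the curve $\varrho=2/Q$ until it is back at $\mu_1$.
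\end{itemize}
By \eqref{Ratio}, the four switches occur near $\Lambda t=5\pi/4,\ 4\pi/3,\ 5\pi/3,\ 7\pi/4$ modulo $2\pi$. A time interval $[t_c,t_r]$ on which the path moves is called \emph{trapped}. Both $\partial_t\varrho$ and $\partial_\mu\varrho$ are nonzero along the path there.

A \emph{crossing} is a time outside the trapped intervals at which $lQ\varrho(t,\bar\mu(t))$ is an even integer for some $1\le l\le K$. The extreme values of $Q\varrho(t,\mu_1)/2$ are close to the irrational numbers $\pm\sqrt2$. So for small $\eps$, we have $\partial_t\varrho\ne0$ at every crossing, and the crossings are finite in number.

Given $J\ge1$ with $3J\le T_\eps$, choose times $0=T_0<T_1<\dots<T_J=T\le3J$ which are not crossings, so that each \emph{stage} $[T_{j-1},T_j]$ has exactly one trapped interval in its interior. In each stage fix a slightly larger open interval $\cT\supset[t_c,t_r]$ whose closure contains no crossing.

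Let $\varrho_*=\pm2/Q$ be the value of $\varrho$ on the trapped interval. During the stage we use the variables
\begin{equation}\label{Variables}
\cK=I+\varrho_*L,\qquad y=L/\cK,\qquad\vartheta=Q(\beta-\varrho_*\alpha).
\end{equation}
The pairs $(\cK,\alpha)$ and $(L/Q,\vartheta)$ are canonical. If $\cK$ is conserved while $\mu$ follows the path, then $I$ is multiplied by
\begin{equation}\label{Gain}
\kappa_j=\frac{1+\varrho_*\bar\mu(t_c)}{1+\varrho_*\bar\mu(t_r)}=1+\frac{\mu_2-\mu_1}4\,\eps+O(\eps^2)\ge e^{\eps/30},
\end{equation}
for either sign of $\varrho_*$.

\subsection{Prescribing the Resonant Coefficients}
For $k\ge1$, let $\mathcal V_k$ be the complex space of smooth even solutions of $\partial_tw=DX(u^0)w$ on $[0,T]$ which depend on the longitude as $e^{ik\varphi}$. The variation of $\omega$ in the direction $w\in\mathcal V_k$ has the form
$$
I^{3/2}\sum_{p\text{ even}}\lambda_p[w](t,\mu)\,e^{i(p\alpha+k\beta)} .
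$$
Near a point where $p+k\varrho=0$ and $\partial_t\varrho\ne0$, the resonance curve is a graph $t=t(\mu)$.

\begin{proposition}\label{Interpolation}
Consider finitely many such points, with the same $k$ and with distinct times in $(0,T)$. At these points, any finite number of $\mu$-derivatives of $\lambda_p[w](t(\mu),\mu)$, including the values, can be prescribed arbitrarily by the choice of $w\in\mathcal V_k$.
\end{proposition}
\begin{proof}
We must show that these linear functionals are independent. We test them on high-frequency solutions.

\textbf{Step 1: waves along the meridians.} Replace $\theta$ by the multiple of the meridian arclength which runs over $[0,\pi]$, keeping its name. This is a smooth time-dependent diffeomorphism of $\RP$ commuting with rotations. Let it act on half-densities. Then $P$ keeps the form given in Lemma \ref{Scalar}, with $\mathfrak v$ replaced by some axisymmetric field $V\partial_\theta$.

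The set $\mathcal L=\{L=0,\ |\xi|_{g_0}=1\}$ is a Lagrangian torus, parametrized by the arclength $\alpha$ along a meridian and the longitude $\beta$ of that meridian. On $\mathcal L$, the symbol $\omega_0$ is a constant $c(t)>0$, and its Hamilton field is $\frac32c\,\partial_\alpha$. For $n$ in a progression $n_0+2\mathbb N$, the torus satisfies the Bohr--Sommerfeld--Maslov condition with Planck constant $1/n$. So every amplitude $\mathsf a(\alpha)e^{ik\beta}$ is the symbol of a Lagrangian distribution $\mathsf y$ with azimuthal number $k$. We use the usual rule \cite{Duistermaat1974}: an operator whose principal symbol $q$ vanishes on $\mathcal L$ acts on symbols as $n^{-1}(-iH_q+q_{\mathrm{sub}})$.

We seek an approximate solution of $\partial_tz+iPz=0$ in the form
$$
z_n=e^{-in^{3/2}\Theta(t)+in^{1/2}\Xi(t,\theta)}\,\mathsf y,\qquad\dot\Theta=c,\qquad\partial_\theta\Xi=-\frac{2V}{3c}.
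$$
The function $\Xi$ is smooth on $\RP$, and is determined up to a function of $t$. Conjugation by the exponential turns $n^{-3/2}(-i\partial_t+P)$ into $-in^{-3/2}\partial_t$ plus an operator with symbol
$$
\omega_0-c+n^{-1/2}q_1+n^{-1}q_2+\cdots .
$$
On $\mathcal L$ we have $q_1=(V+\frac32c\,\partial_\theta\Xi)\xi_\theta=0$. The term $q_2$ is real because $P_0$ is self-adjoint, and it contains the summand $\partial_t\Xi$. We use the freedom in $\Xi$ to make its mean on $\mathcal L$ vanish.

The leading operator on amplitudes is then $\mathsf T=-\frac32ic\,\partial_\alpha+q_2$, which is conjugate to a multiple of $\partial_\alpha$ by a unimodular function. With $\mathsf a\sim\sum n^{-m/2}\mathsf a_m$, the equations are $\mathsf T\mathsf a_0=0$ and
$$
\mathsf T\mathsf a_{m+1}=(i\partial_t+\mathsf T_1)\mathsf a_m+\text{terms in }\mathsf a_0,\dots,\mathsf a_{m-1},
$$
where $\mathsf T_1$ is a differential operator in $\alpha$. The solvability condition is a linear ordinary differential equation for the component of $\mathsf a_m$ in the one-dimensional kernel of $\mathsf T$. So we can solve to any order, with $\mathsf a_0$ nowhere zero. (Similar reductions on the circle are carried out in \cite{AB2015}.)

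By Lemma \ref{Scalar}, there are exact solutions $w_n\in\mathcal V_k$ which differ from $Ez_n$ by any prescribed negative power of $n$, in any prescribed $C^m$ norm. Up to such errors, their normal displacement away from the poles is
\begin{equation}\label{WKB}
\nu_n=n^{-1/4}e^{ik\varphi}\sum_\pm\mathsf b_\pm(t,\theta,n^{-1/2})\,e^{i(-n^{3/2}\Theta\pm n\theta+n^{1/2}\Xi)},
\end{equation}
with $\mathsf b_\pm$ smooth and $\mathsf b_\pm(t,\theta,0)\ne0$.

\textbf{Step 2: the coefficients.} The variation of the metric is $2\nu\,\mathrm{II}$ plus a Lie derivative of $g$, where $\mathrm{II}$ is the second fundamental form. The Lie derivative contributes to $\omega$ a Poisson bracket with $\omega_0$, whose resonant Fourier coefficients vanish. On the resonance curve, $\lambda_p[w]$ is therefore the Fourier coefficient of $-\frac32|\xi|_g^{-1/2}\,\mathrm{II}(\xi,\xi)\,\nu$ at $I=1$. Since $\mathrm{II}>0$, it is the integral in $\alpha$ of $e^{-ik\varphi}\nu$ against a smooth weight which vanishes nowhere.

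Along a geodesic, $\theta$ has a non-degenerate minimum $\theta_0(t,\mu)\in(0,\pi/2)$. Here $\sin\theta_0=\mu+O(\eps)$ in $C^1$, so $\partial_\mu\theta_0>0$. The only other critical point is antipodal to this one and makes the same contribution. By \eqref{WKB} and stationary phase,
$$
\lambda_p[w_n](t(\mu),\mu)=n^{-3/4}\sum_\pm\mathsf c_\pm(\mu,n^{-1/2})e^{i\Psi_\pm},\qquad
\Psi_\pm=-n^{3/2}\Theta\pm n\theta_0+n^{1/2}\Xi(t,\theta_0).
$$
The $\mathsf c_\pm$ are smooth, $\mathsf c_\pm(\mu,0)\ne0$, and the formula may be differentiated in $\mu$.

At the given point, $d\Psi_\pm/d\mu$ is asymptotic to a nonzero multiple of $n^{3/2}$ if $t'(\mu)\ne0$, and of $n$ if $t'(\mu)=0$. Higher derivatives of $\Psi_\pm$ are $O(n^{3/2})=o(|d\Psi_\pm/d\mu|^2)$. So in any nontrivial combination of the functionals at the $j$-th point, the highest derivative dominates. Its value on $w_n$ is
$$
n^{m_j}\Big(\sum_\pm c_{j,\pm}e^{i\Psi_{j,\pm}}+o(1)\Big),\qquad c_{j,\pm}\ne0 .
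$$

\textbf{Step 3: independence.} Suppose a sum of such combinations vanishes, and label the points so that $m_1$ is the largest exponent. Multiply by $n^{-m_1}e^{-i\Psi_{1,+}}$, and average over $n\in[M,2M]$ in the progression. For $j\ne1$, the phase difference has a nonzero $n^{3/2}$ term, because $\Theta$ is strictly increasing. By van der Corput's second derivative test, its average is $O(M^{-1/4})$. The average of $e^{i(\Psi_{1,-}-\Psi_{1,+})}=e^{-2in\theta_0}$ also tends to zero, since $0<4\theta_0<2\pi$. Letting $M\to\infty$ gives $c_{1,+}=0$, a contradiction.
\end{proof}

\section{Resonant Normal Form}\label{5}
We now perturb the background so that, along the itinerary, the geodesic flow is resonant only where we want it to be. Below, $t_\bullet$ stands for either endpoint of a trapped interval. Estimates are uniform for $I$ in compact subsets of $(0,\infty)$.

\begin{proposition}\label{NormalForm}
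Let numbers $B_\bullet>0$ and $s_\bullet\in\mathbb R$ be given for every endpoint $t_\bullet$. There are smooth solutions $u^\delta$ on $[0,T]$, converging to $u^0$ in $C^\infty$, and homogeneous canonical coordinates $(I,L,\alpha,\beta)$ near the itinerary, $O(\delta)$-close in $C^\infty$ to those of Section \ref{4}, such that in each stage
$$
\omega^\delta=\cK^{3/2}\cH+\mathcal R,\qquad\cH=\cH_0(t,y)+\delta^2Z(t,y)+\delta W(t,\vartheta).
$$
Here $\cK,y,\vartheta$ are formed from the new coordinates by \eqref{Variables}, $\cK^{3/2}\cH_0$ is the function $\omega_0(t,I,L)$, and:

(1) $|\nabla\mathcal R|=O(\delta^K)$ where $|\mu-\bar\mu(t)|=O(\delta^{1/2})$.

(2) $Z$ and $W$ are polynomials in $\delta$ with smooth coefficients, $W$ is supported in $t\in\cT$, and
$$
W=2\re\big[(a(t)+\delta a_1(t))e^{i\vartheta}+\delta a_2(t)e^{2i\vartheta}\big]+O(\delta^2).
$$

(3) $a\ne0$ on $(t_c,t_r)$. At each endpoint $t_\bullet$ we have $a=a_2=0$, $2\dot a=B_\bullet$ and $2a_1=B_\bullet s_\bullet$.
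\end{proposition}
\begin{proof}
\textbf{Step 1: the solutions.} Let $u^\delta$ have the data
$$
u^0(0)+\sum_{j=1}^K\delta^j\,2\re\sum_{l=1}^jw_{j,l}(0),\qquad w_{j,l}\in\mathcal V_{lQ}.
$$
The coefficients of the formal expansion in $\delta$ solve inhomogeneous linearized equations, so they are smooth. Apply Lemma \ref{Perturb} to the expansion of order $K+1$, and interpolate. It follows that $u^\delta$ exists and agrees with the expansion of order $K$ up to $O(\delta^{K+1})$ in $C^\infty$. The coefficient of $\delta^j$ contains only the azimuthal numbers $lQ$ with $|l|\le j$. It equals $2\re\sum_lw_{j,l}$ plus terms determined by the earlier choices.

\textbf{Step 2: the homological equation.} Work in a thin neighbourhood of the itinerary in the $(t,\mu)$-plane. Suppose the terms of order less than $j$ in $\omega^\delta$ have been normalized. Expand the term of order $j$ in harmonics
$$
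I^{3/2}c(t,\mu)e^{i(p\alpha+k\beta)},\qquad k=lQ,\quad|l|\le j .
$$
Composition with the time-one map of $\delta^jI\chi(t,\mu)e^{i(p\alpha+k\beta)}$, plus its conjugate, changes $c$ by a nonzero multiple of $(p+k\varrho)\chi$.

For all but finitely many harmonics, $|p+k\varrho|\gtrsim1+|p|$. For the others, apart from $p=k=0$, the divisor has simple zeros on finitely many arcs. Each arc either passes through a crossing, or slightly prolongs a trapped segment. We can remove any coefficient that vanishes on these arcs. What remains are the following terms.
\begin{itemize}
\item[(i)] The term $p=k=0$. It is absent for $j=1$, and goes into $Z$.
\item[(ii)] For a trapped segment, terms $\cK^{3/2}a_{j,l}(t)e^{il\vartheta}$, where $a_{j,l}$ is supported in $\cT$ and agrees with $(I/\cK)^{3/2}c$ on the arc. They go into $W$.
\item[(iii)] For a crossing, a term whose coefficient is the restriction of $c$ to the arc, viewed as a function of $\mu$, times a cut-off in $t$.
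\end{itemize}

\textbf{Step 3: choice of $w_{j,l}$.} On each arc with $l>0$, the coefficient $c$ is $\lambda_p[w_{j,l}]$ plus a function already determined. By Proposition \ref{Interpolation}, we can choose $w_{j,l}$ so that $c$ vanishes to order $2K+2$ at each crossing, and so that $a=a_{1,1}$, $a_1=a_{2,1}$, $a_2=a_{2,2}$ satisfy the conditions at the endpoints. The terms (iii) are then $O(|\mu-\bar\mu|^{2K+2})$, and we put them into $\mathcal R$. Later changes of variables move $\mu$ by $O(\delta)$, so (1) holds after $K$ steps.

It remains to arrange, at $j=1$, that $a$ has no interior zeros. Let $\mathcal V'\subset\mathcal V_Q$ be the common kernel of the functionals just prescribed. Small changes of $w_{1,1}$ in a finite-dimensional subspace of $\mathcal V'$ create no new zeros near the endpoints, where the zeros are simple. For each interior time $t$, Proposition \ref{Interpolation} provides an element of $\mathcal V'$ which changes $a(t)$. By compactness, there is a finite-dimensional subspace which does so at every time away from the endpoints. In it, the condition $a(t)=0$ has real codimension two for each $t$. Hence almost every small element of the subspace removes all interior zeros.
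\end{proof}

In the new coordinates, the derivation \eqref{Scales} reads
$$
\cD=\partial_t+\{\eta^{-1}\omega^\delta+G,\,\cdot\,\}.
$$
The function $G$ is the sum of $\mathfrak v^\delta\cdot\xi$ and the Hamiltonian produced by the time dependence of the coordinates. The latter is single-valued, because homogeneous canonical maps preserve $\xi\,dx$.

\begin{lemma}\label{Drift}
Let $\epsilon>0$. In each stage, on a neighbourhood of the itinerary,
$$
G=\bar G+\{\cK^{3/2}\cH,\chi\}+G^\sharp,\qquad\int\sup|\nabla G^\sharp|\,dt\le C\epsilon\delta+C_\epsilon\delta^2 .
$$
Here $\chi$ and $\bar G$ are bounded in $C^\infty$ as $\delta\to0$. The function $\bar G$ depends only on $(t,\cK,y,\vartheta)$, and its $\vartheta$-dependent part is supported in $t\in\cT$.
\end{lemma}
\begin{proof}
We have $G=G_0+\delta G_1+O(\delta^2)$, where $G_0$ does not depend on $\beta$, and $G_1$ contains only the azimuthal numbers $\pm Q$. Since $\partial_I\omega_0\ne0$, the function $G_0$ equals its mean in $\alpha$ plus $\{\omega_0,\chi_0\}$. Replacing $\omega_0$ by $\cK^{3/2}\cH$ in this bracket modifies $G_1$ by terms of the same type. Now treat $G_1$ as in Step 2 above, putting the terms (ii) into $\bar G$. At each crossing, multiply the resonant harmonic by a time cut-off of width $\epsilon$ and put it into $G^\sharp$, together with all terms $O(\delta^2)$.
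\end{proof}

\section{Capture and Release}\label{6}
Fix a stage. We study the level curves of $\cH(t,\cdot,\cdot)$ on the cylinder with coordinates $(y,\vartheta)$. A curve is \emph{rotating} if it is a graph over $\vartheta$; its \emph{action} is then the mean of $y$. It is \emph{librating} if it bounds a disc; its action is then the area divided by $2\pi$. Write $\bar y(t)$ for the value of $y$ on the itinerary.

\subsection{The Pendulum}
The derivative $\partial_y\cH_0$ is a positive multiple of $\varrho-\varrho_*$. For $t\in\cT$ it therefore has a simple zero $y_*(t)$, with $\dot y_*\ne0$ and $y_*=\bar y$ on $[t_c,t_r]$. Changing the sign of $y$ or of $\cH$ affects neither level curves nor areas. So in describing them we may assume that
$$
\gamma=\partial_y^2\cH_0(t_\bullet,y_*(t_\bullet))>0,\qquad b=\dot y_*(t_\bullet)>0
$$
at both endpoints. These numbers depend only on the background.

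Near an endpoint, put $t=t_\bullet+\delta s$ and $y=\bar y(t_\bullet)+\delta Y$. By Proposition \ref{NormalForm}, after subtracting a function of $t$,
$$
\delta^{-2}\cH\longrightarrow\frac\gamma2(Y-bs)^2\pm B_\bullet(s+s_\bullet)\cos\vartheta\quad\text{in }C^\infty_{\mathrm{loc}} .
$$
The two separatrix branches of this pendulum have actions $bs\pm\frac4\pi\sqrt{B_\bullet|s+s_\bullet|/\gamma}$. Introduce a size $S_\bullet$ and an \emph{inner time} $\varsigma$ by
$$
S_\bullet=\frac{4B_\bullet}{\pi^2\gamma b},\qquad\varsigma=\frac{b(s+s_\bullet)}{S_\bullet}.
$$
The separatrix actions become
\begin{equation}\label{Separatrix}
Y_\pm(\varsigma)=-bs_\bullet+S_\bullet\big(\varsigma\pm2\sqrt{|\varsigma|}\big).
\end{equation}
There is one rotating curve for each action outside $[Y_-,Y_+]$, and one librating curve for each action in $(0,Y_+-Y_-)$.

\subsection{Adiabatic Barriers}
A family of level curves whose action does not depend on $t$ is called \emph{regular} on a time interval if at each time it is of one of the following kinds. The numbers $Y$ and $\mathsf A>0$ are independent of $\delta$, and $C_1$ is a large constant.
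\begin{itemize}
\item[(R1)] $|t-t_\bullet|\le C_1\delta$, and the curve is either rotating with action $\bar y(t_\bullet)+\delta Y$, where $Y\notin[Y_-(\varsigma),Y_+(\varsigma)]$, or librating with action $\delta\mathsf A$, where $\mathsf A<Y_+(\varsigma)-Y_-(\varsigma)$.
\item[(R2)] $t\le t_c-C_1\delta$ or $t\ge t_r+C_1\delta$, and the curve is rotating with action $\bar y(t)+\delta Y$. Where $W=0$, this means the circle $y=\bar y+\delta Y$.
\item[(R3)] $t_c+C_1\delta\le t\le t_r-C_1\delta$, and the curve is librating around the center near $y=y_*$, with action $\delta\mathsf A$.
\end{itemize}

In each case a change of scale shows that these curves exist and are uniformly non-degenerate. In case (R1), use the variables $(s,Y)$. For the other cases, put $\tau=\delta+\mathrm{dist}(t,\{t_c,t_r\})$.

In case (R2) with $t\in\cT$, measure $t$ and $y$ in units of $\tau$, and $\cH$ in units of $\tau^2$. Then $\cH$ is bounded in $C^\infty$ and $|\partial_y\cH|\ge c$. Its $\vartheta$-dependent part is $O(1/C_1)$, since $W=O(\tau)$.

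In case (R3), measure $t$ in units of $\tau$, $y-y_*(t)$ in units of $\sqrt{\delta\tau}$, and $\cH$ in units of $\delta\tau$. By Proposition \ref{NormalForm}, $|a+\delta a_1|\simeq\tau$ and the remaining part of $W$ is $O(\delta\tau)$. So $\cH$ is an $O(\sqrt\delta)$ perturbation of a pendulum with coefficients bounded above and below. The curve surrounds the non-degenerate center, and encloses a scaled area between $c\sqrt\delta$ and $O(C_1^{-1/2})$.

Consequently, on the band of curves whose actions are within $c\delta$ of a regular family, there are action-angle variables with the following bounds. The action $\mathcal J$ satisfies $|\nabla_{y,\vartheta}\mathcal J|\le C$. Derivatives of order $m\ge1$ of $\mathcal J/\delta$ and of the angle are $O(\delta^{-2m})$. For $t\in\cT$, the frequency $|\partial\cH/\partial\mathcal J|$ is at least $c\delta$.

Let $\mm_t$ be any measures given by Lemma \ref{Liouville} for the family $u^\delta$.

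\begin{lemma}\label{Barrier}
Let $\mathcal B(t)$, $t_1\le t\le t_2$, be the disc bounded by a regular librating family, or the annulus between two regular rotating families. Let $\cI\subset(0,\infty)$ be a compact interval. Form $\mathcal B^+$ by moving the boundary actions outward by a small fixed multiple of $\delta$, and let $\cI^+$ be a neighbourhood of $\cI$. Then, as $\delta\to0$,
$$
\mm_{t_2}\{(y,\vartheta)\in\mathcal B^+(t_2),\ \cK\in\cI^+\}\ge\mm_{t_1}\{(y,\vartheta)\in\mathcal B(t_1),\ \cK\in\cI\}-o(1).
$$
\end{lemma}
\begin{proof}
Take $F=F_1(\cK)F_0(t,y,\vartheta)$ with values in $[0,1]$, equal to one on the smaller set and supported in the larger one. On each band between them, let $F_0$ be a fixed smooth function of the action in units of $\delta$. Then $F$ is moderate, $|\nabla F|\le C/\delta$, and $|\mu-\bar\mu|=O(\delta^{1/2})$ on its support. It Poisson commutes with $\omega_*:=\cK^{3/2}\cH$. By Lemma \ref{Drift} and the Jacobi identity,
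$$
\cD F=\big(\partial_tF+\{\bar G,F\}\big)+\{\omega_*,\{\chi,F\}\}+\{G^\sharp,F\}+\eta^{-1}\{\mathcal R,F\}.
$$

The first term is a function of $(t,\cK,y,\vartheta)$, supported in the bands and in $t\in\cT$. It has mean zero over the angle on each level curve. For $\{\bar G,F\}$ this is because it is an angle derivative. For $\partial_tF$ it is because the integral of any compactly supported function of $\mathcal J$ over the cylinder is independent of $t$. Integrating in the angle and dividing by the frequency, we write the first term as $\{\omega_*,F_2\}$ with $F_2$ moderate.

Put $\tilde F=F-\eta(F_2+\{\chi,F\})$. Since $\eta=\delta^{200}$ and $\nabla\mathcal R=O(\delta^{300})$,
$$
\tilde F=F+O(\delta),\qquad\cD\tilde F=\{G^\sharp,F\}+O(\delta).
$$
By Lemmas \ref{Liouville} and \ref{Drift}, the integral $\int F\,d\mm_t$ changes by at most $C\epsilon+o(1)$ between $t_1$ and $t_2$. As $\epsilon$ is arbitrary, the claim follows.
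\end{proof}

\subsection{One Stage of the Acceleration}
We cannot follow the ripple through a separatrix. Instead we enclose it between barriers, and use an upper bound for the density to discard small regions.

\begin{proposition}\label{Stage}
Consider the $j$-th stage. Let $D,d,\epsilon>0$ and a compact interval $\cI\subset(0,\infty)$ be given, and let $\cI'$ be the closed $\epsilon$-neighbourhood of $\kappa_j\cI$. There are numbers $d'$ and $B_c,s_c,B_r,s_r$, depending only on these data and on the background, with the following property. Let $u^\delta$ be any family from Proposition \ref{NormalForm} with these values, and suppose $\mm_t$ has density at most $D/\delta$. Then
$$
\mm_{T_j}\{|\mu-\bar\mu|\le d'\delta,\ I\in\cI'\}\ge\mm_{T_{j-1}}\{|\mu-\bar\mu|\le d\delta,\ I\in\cI\}-\epsilon-o(1).
$$
\end{proposition}
\begin{proof}
We apply Lemma \ref{Barrier} five times, with enlargements as small as we like. The variable $\cK$ then stays arbitrarily close to $(1+\varrho_*\bar\mu(t_c))\cI$, and we no longer mention it. The coordinates are canonical. So there is a constant $C_*$, depending only on $D$ and $\cI$, such that a region of the cylinder with area $2\pi\delta\mathsf A$ carries mass at most $C_*\mathsf A$.

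\textbf{Step 1: approach.} Choose $B_c$ and $s_c$ so that $S_c=5d$ and $bs_c=2S_c$. By \eqref{Separatrix},
$$
Y_\pm=S_c\big(\varsigma-2\pm2\sqrt{|\varsigma|}\big).
$$
For $\varsigma\le0$ we have $Y_+\le-S_c$. The incoming mass lies in the annulus $|Y|\le2d$, whose boundary is therefore regular from $T_{j-1}$ until $\varsigma=0$. At that moment the mass lies in $|Y|\le S_c/2$.

\textbf{Step 2: capture.} As $\varsigma$ runs from $0$ to $1$, the interval $[Y_-,Y_+]$ expands monotonically from $\{-2S_c\}$ to $[-3S_c,S_c]$. Fix $\epsilon'\in(0,1)$ with $4C_*\epsilon'S_c\le\epsilon/2$. The annulus with boundary actions $-(3+\epsilon')S_c$ and $(1+\epsilon')S_c$ contains the mass at $\varsigma=0$, and its boundary is regular for $0\le\varsigma\le1$. At $\varsigma=1$ it contains the disc of action $(4-\epsilon')S_c\delta$. The rest of the slightly enlarged annulus carries mass at most $4C_*\epsilon'S_c$, which we discard.

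\textbf{Step 3: transport.} Take $s_r=0$, and choose $B_r$ so small that $S_r\le S_c$ and $6C_*S_r\le\epsilon/2$. Put $\varsigma_0=-(S_c/S_r)^2$. We have $Y_+-Y_-\ge4S_c$ for $\varsigma\ge1$ near $t_c$, and for $\varsigma\le\varsigma_0$ near $t_r$. So the boundary of the disc is regular until the inner time $\varsigma_0$ near $t_r$. At that moment the mass is still inside the island.

\textbf{Step 4: release.} Near $t_r$ we have $Y_\pm=S_r(\varsigma\pm2\sqrt{|\varsigma|})$. For $\varsigma\le0$, the function $Y_-$ is increasing and $Y_+\le S_r$. Put $Y_0=Y_-(\varsigma_0)-3S_r$. The annulus with boundary actions $Y_0$ and $2S_r$ contains the island at time $\varsigma_0$, and its boundary is regular for $\varsigma_0\le\varsigma\le0$. At $\varsigma=0$ we discard the part with action above $-3S_r$, which carries mass at most $6C_*S_r$.

\textbf{Step 5: departure.} For $\varsigma\ge0$ we have $Y_-\ge-S_r$. So the remaining annulus, with actions between $Y_0-S_r$ and $-3S_r$, has regular boundary until time $T_j$. There $W=0$, and we may take $d'=2(|Y_0|+2S_r)$. The statement about $I$ follows from \eqref{Gain}.
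\end{proof}

\section{Concluding the Proof of Theorem \ref{Thm1}}\label{7}
Let $s\ge31$ and $\sigma=s-1/2$. Fix $J$ with $3J\le T_\eps$, and put $\kappa=\kappa_1\cdots\kappa_J\ge e^{J\eps/30}$. Write $\Pi_{[a,b]}$ for the projection to the degrees in $[a,b]$.

\textbf{Step 1: the scalar equation.} Fix a function $F_*\in C_c^\infty((1,2)\times(-1,1))$ with $0\le F_*\le1$ and $F_*\not\equiv0$. In the coordinates of Proposition \ref{NormalForm} at $t=0$, put
$$
\mathcal O=\Pi_{[1/(2h),\,4/h]}\Op_h\big(F_*(I,(\mu-\mu_1)/\delta)\big),\qquad
\Gamma=\frac{\mathcal O\mathcal O^*}{\Tr\mathcal O\mathcal O^*}.
$$
The projection changes the operator by $O(h^\infty)$. We have $\|\mathcal O\|\le1+o(1)$ and $\Tr\mathcal O\mathcal O^*=(c+o(1))\delta h^{-2}$, with $c>0$ depending only on $F_*$. By Lemma \ref{Liouville}, the measures $\mm_t$ have density at most $D/\delta$, and $\mm_0$ gives mass $1-o(1)$ to $\{|\mu-\mu_1|\le\delta,\ 1\le I\le2\}$.

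The constant $D$ does not depend on the family $u^\delta$. We may therefore apply Proposition \ref{Stage} to the $J$ stages in succession, with $\epsilon$ sufficiently small, to fix all the numbers $B_\bullet,s_\bullet$. Only then do we choose $u^\delta$ by Proposition \ref{NormalForm}. For small $\delta$, the measure $\mm_T$ gives mass at least $1/2$ to $\{\kappa/2\le|\xi|_{g_0}\le3\kappa\}$.

Since $\mm_T$ is linear in $\Gamma$, the same holds for the projection onto one of the unit eigenvectors $z_0$ of $\Gamma$ with positive eigenvalue. Thus $z(t)=U(t)z_0$ satisfies
$$
z_0=\Pi_{[1/(2h),\,4/h]}z_0,\qquad
\big\|\Pi_{[\kappa/(3h),\,4\kappa/h]}z(T)\big\|_{L^2}\ge\tfrac12 ,
$$
and $\|z(t)\|_{H^m}\le C_mh^{-m}$ on $[0,T]$ for every real $m$.

\textbf{Step 2: the linearized equation.} Let $w$ solve $\partial_tw=DX(u^\delta)w$ with data $Ez_0$. By Lemma \ref{Scalar},
$$
\|w-Ez\|_m=O(h^{-m-1/4}),\qquad\|w\|_m=O(h^{-m-3/4}).
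$$
The principal symbols of $E_1,E_2$ are close to those for the round sphere, so the ellipticity constants at high frequency do not depend on $\eps$. Put $\Pi=\Pi_{[\kappa/(4h),\,5\kappa/h]}$. Let $v$ be the real or the imaginary part of $\eps h^{\sigma+3/4}w$, whichever has the larger $\|\Pi v(T)\|_\sigma$. For small $\delta$,
$$
\|v(0)\|_\sigma\le C_s\eps,\qquad\|\Pi v(T)\|_\sigma\ge c_s\eps\kappa^s,\qquad\sup_t\|v\|_m\le C_mh^{\sigma-m}.
$$

\textbf{Step 3: the nonlinear equation.} By \eqref{Tame}, the residual of $u^\delta+v$ is $O(\|v\|_6^2)=O(h^{2\sigma-12})$ in $\|\cdot\|_0$. Also $\|v\|_{30}\to0$. By Lemma \ref{Perturb}, the solution $u$ with data $u^\delta(0)+v(0)$ is smooth on $[0,T]$, satisfies $\|u\|_{28}\le C_s\eps$, and
$$
\|\Pi(u-u^\delta-v)\|_\sigma\le Ch^{-\sigma}h^{2\sigma-12}\to0 .
$$
Moreover $\|\Pi u^\delta\|_\sigma\to0$, since $u^\delta$ is bounded in $C^\infty$, and $\|u^\delta(0)\|_\sigma\le C_s\eps$ for small $\delta$. Fixing $\delta$ small and returning to the unknowns $(\zeta,\phi)$, we obtain
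$$
\|(\zeta,\phi)(0)\|_{\cX^s}\le C_s\eps,\qquad
\|(\zeta,\phi)(T)\|_{\cX^s}\ge c_s\,\eps\,e^{sJ\eps/30},\qquad T\le3J ,
$$
where we may assume $c_s\le1\le C_s$.

\textbf{Step 4: choice of $J$.} Given $2\le A\le\eps^{-2}$, take
$$
J=\Big\lceil\frac{30}{s\eps}\log\frac{C_sA}{c_s}\Big\rceil .
$$
Let $s_0=\max(31,200/c_0)$, with $c_0$ as in Proposition \ref{Background}. If $s\ge s_0$ and $\eps$ is small depending on $s$, then $3J\le T_\eps$, as required. The data have size at most $C_s\eps$, and the norm at time $T$ is at least $AC_s\eps$. The time $T$ is at most a constant depending on $s$ times $\eps^{-1}\log A$. Renaming $C_s\eps$ as $\eps$ proves Theorem \ref{Thm1}.\qed

\end{document}
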